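\documentclass[10pt,a4paper]{article}

\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\vk}{\varkappa}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Fibration Theorems for Collapsing Alexandrov Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an Alexandrov space which collapses to a space with only weak singularities is a fiber bundle over that space. This solves the fibration problem raised by Yamaguchi in 1996. No assumption is made on the singularities of the collapsing space, and the constants do not depend on its dimension. We deduce that every almost nonnegatively curved Alexandrov space has a finite cover which fibers over a torus whose dimension is the first Betti number of the given space.
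\end{abstract}

\section{Introduction}

The topological study of collapse under a lower curvature bound starts from the fibration theorem of Yamaguchi \cite{y91}: a closed Riemannian manifold with sectional curvature at least $-1$ which is sufficiently Gromov-Hausdorff close to a given closed Riemannian manifold is a fiber bundle over it.

The natural setting for such a statement is the class of Alexandrov spaces \cite{bgp}, which is closed under taking limits. In \cite{y96}, Yamaguchi considered an Alexandrov space $M$ close to an Alexandrov space $X$ all of whose points are almost regular. He constructed an almost Lipschitz submersion $M\to X$ and conjectured that one again obtains a locally trivial fibration.

Over a small ball in $X$, a fibration is provided by the Morse theory of Perelman \cite{p93}. The difficulty is to glue these local fibrations. Interpolating between two of them produces linear combinations of distance functions with coefficients of both signs. Perelman's theory does not apply to such maps, and there is no implicit function theorem at the singular points of $M$.

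\subsection{Statement of the Main Results}

We work with a notion of closeness which is weaker than Gromov-Hausdorff closeness. A map $h:M\to X$, not necessarily continuous, is called a \textit{$\mu$-submetry at scale $\ell$} if preimages of bounded sets are bounded and
\begin{itemize}
\item[(a)] $\dd(h(y),h(y'))\le\dd(y,y')+\mu$ whenever $\dd(y,y')\le\ell$;
\item[(b)] whenever $\dd(h(y),x)\le\ell$, there is $y'\in M$ with $\dd(h(y'),x)\le\mu$ and $\dd(y,y')\le\dd(h(y),x)+\mu$.
\end{itemize}
Every Gromov-Hausdorff $\mu$-approximation is a $2\mu$-submetry at every scale.

\begin{theorem}\label{main}
For every integer $k\ge1$ and every $\varepsilon>0$ there is $\delta=\delta(k,\varepsilon)>0$ with the following property. Let $M$ and $X$ be Alexandrov spaces with curvature $\ge-1$ and $\dim X=k$. Let $0<\ell\le1$, and let $U\subset X$ be an open set each point of which has a $(k,\delta)$-strainer of length at least $\ell$. Let $h:M\to X$ be a $\delta\ell$-submetry at scale $\ell$.

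Then there are an open set $\hat U\subset M$ and a surjective locally trivial fibration
$$f:\hat U\to U$$
with compact fibers such that
\begin{itemize}
\item[(i)] $\hat U\supset h^{-1}(U')$, where $U':=\{x:B_{\varepsilon\ell}(x)\subset U\}$, and $\dd(f,h)<\varepsilon\ell$ on $\hat U$;
\item[(ii)] for every $y\in\hat U$ and all sufficiently small $r>0$,
$$B_{r/(1+\varepsilon)}(f(y))\subset f(B_r(y))\subset B_{(1+\varepsilon)r}(f(y)).$$
\end{itemize}
In particular, if $U=X$, then $M$ is a fiber bundle over $X$.
\end{theorem}

This establishes the bundle structure conjectured by Yamaguchi. Our map is constructed differently from the one in \cite{y96}, and we make no claim about that particular map. Some restriction on the singularities of the base is necessary, as the collapse of $\mathbb S^3$ along a Seifert fibration shows.

Several weaker results were known. Perelman \cite{p97} obtained the exact homotopy sequence of a fibration whenever the limit has no proper extremal subsets. By the work of Rong and Xu \cite{rx} and Xu and Yao \cite{xy}, Yamaguchi's map is a Hurewicz fibration. The closest result that we know of is due to Fujioka \cite{f}. He proved local triviality when the volumes of all spaces of directions of $M$ have a lower bound which is large compared with $\delta$. Theorem \ref{main} removes this assumption, so that the singularities of $M$ may be arbitrarily sharp.

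\bigskip

Our second result extends the pinching theorem of \cite{y91} from manifolds to Alexandrov spaces. We write $b_1(M)$ for the first Betti number with real coefficients.

\begin{theorem}\label{torus}
For every $n$ there is $\varepsilon(n)>0$ such that every compact $n$-dimensional Alexandrov space $M$ with curvature $\ge-1$ and $\mathsf{diam}(M)<\varepsilon(n)$ has a finite cover which is a fiber bundle over the torus of dimension $b_1(M)$.
\end{theorem}

The proofs bear some resemblance to the work of Bacher and Sturm \cite{bs} on Euclidean and spherical cones. There the singular points are never smoothed. The cosine formula of the cone gives a strict inequality between cross distances, and comparing two matched pairs then shows that they cannot meet at the vertex along different lines.

Both devices have loose analogues here, although no measures are transported. We define a matching between $M$ and $X$ by linear equations in many distance functions. Comparing two matched pairs shows that no point of $M$, however singular, has two partners. We then move the directions of these distance functions into an iterated spherical cone over the space of directions, where the cosine formula makes all cross distances strictly larger than $\pi/2$. This allows us to apply Perelman's theorem on $M\times\R^N$. The linear algebra behind the last step is a variant of Naimark's dilation of a tight frame to an orthonormal basis, see \cite{hl}. The estimates for strainers in Section \ref{secstrainer} are of the kind developed in \cite{bgp,y96}.

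\subsection{Basic Definitions and Notations}

An \textit{Alexandrov space} is a complete length space of finite dimension with curvature bounded from below. It may have boundary. Its closed bounded subsets are compact. The \textit{space of directions} at $y$ is denoted by $\Sigma_y$. For a compact set $A\not\ni y$, the set of directions of shortest paths from $y$ to $A$ is denoted by $\Uparrow_y^A\subset\Sigma_y$.

A \textit{$(k,\delta)$-strainer} at $x$ consists of points $a_{\pm1},\dots,a_{\pm k}$ whose comparison angles satisfy
$$\tilde\angle a_ixa_{-i}>\pi-\delta,\qquad \tilde\angle a_ixa_{i'}>\tfrac\pi2-\delta\quad\text{for }i'\ne\pm i.$$
Its \textit{length} is $\min_i\dd(x,a_i)$. It remains a $(k,\delta)$-strainer when the points $a_i$ are moved towards $x$ along shortest paths.

Throughout, $\vk$ stands for a number, vector or matrix whose norm is bounded by a function of $k$ and $\delta$ tending to $0$ as $\delta\to0$. It may change from one occurrence to the next, and $\delta$ is always assumed small in terms of $k$. The vector all of whose entries equal $1$ is denoted by $\one$.

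\subsection{Some Technical Ingredients}

The proof of Theorem \ref{main} rests on three known results. The first is \cite[Theorems 5.4 and 9.4]{bgp}, stated at the scale at which we use it.

\begin{lemma}[Strainer charts]\label{chart}
Let $X$ be a $k$-dimensional Alexandrov space with curvature $\ge-\delta$, and let $(a_i)$ be a $(k,\delta)$-strainer at $x$ with $\dd(x,a_i)=\delta^{-1/4}$. Then $(\dd(a_1,\cdot),\dots,\dd(a_k,\cdot))$ is an open $(1+\vk)$-bi-Lipschitz embedding of $B_{100}(x)$ into $\R^k$.
\end{lemma}

The second is due to Lang and Schroeder \cite{ls}; see also \cite{s}.

\begin{lemma}[Lang/Schroeder]\label{langschroeder}
For finitely many directions $\zeta_i\in\Sigma_y$ and numbers $t_i\ge0$,
$$\sum_{i,i'}t_it_{i'}\cos\angle(\zeta_i,\zeta_{i'})\ge0.$$
\end{lemma}

The third requires a definition.

\begin{definition}[Regular map]\label{regular}
A function on an open subset $\mathcal O$ of an Alexandrov space is {\rm admissible} if it is given as a finite sum $g=\sum_r\psi_r(\dd(A_r,\cdot))$, where the sets $A_r$ are compact and disjoint from $\mathcal O$ and the functions $\psi_r$ are smooth, increasing and concave. For two such sums one puts
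$$\la g,\tilde g\ra_y:=\sum_{r,s}\psi_r'\,\tilde\psi_s'\,\max\left\{\cos\angle(\xi,\tilde\xi):\ \xi\in\ \Uparrow_y^{A_r},\ \tilde\xi\in\ \Uparrow_y^{\tilde A_s}\right\}.$$
A map $(g_1,\dots,g_q)$ with admissible components is {\rm regular} at $y$ if $\la g_i,g_{i'}\ra_y<0$ for all $i\ne i'$ and there is a tangent vector at $y$ along which all $g_i$ have positive derivative.
\end{definition}

\begin{lemma}[Perelman]\label{perelman}
Let $\mathcal N\subset\R^q$ be open, and let $g:\mathcal O\to\mathcal N$ be a proper map with admissible components which is regular at every point. Then $g$ is a locally trivial fibration.
\end{lemma}

For the proof we refer to \cite{p93}; see also \cite{k}. The passage from the local product structure to a bundle uses the theory of Siebenmann \cite{si}. It is essential for us that Lemma \ref{perelman} involves no smallness assumption and no volume bound.

\section{Spherical Cones over Spaces of Directions}

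In this section $M$ is an Alexandrov space, $O\subset M$ is bounded and open, and $A_1,\dots,A_J$ are compact sets disjoint from $\overline O$. We put $d_j:=\dd(A_j,\cdot)$ and $\bd:=(d_1,\dots,d_J)$.

\subsection{Obtuse Families in Spherical Cones}

The space of directions of $M\times\R^m$ at $(y,t)$ is the $m$-fold spherical cone over $\Sigma_y$. Given $\xi,\xi'\in\Sigma_y$ and $b,b'\in\R^m$, the distance in this cone between the directions of $(\xi,b)$ and $(\xi',b')$ satisfies
$$\cos\angle\big((\xi,b),(\xi',b')\big)=\frac{\cos\angle(\xi,\xi')+\la b,b'\ra}{\sqrt{1+|b|^2}\,\sqrt{1+|b'|^2}}.$$
Thus directions which are close together in $\Sigma_y$ may have lifts which form an obtuse angle.

\begin{definition}[Obtuse matrix]
A matrix $H\in\R^{k\times J}$ of rank $k$ with $H\one=0$ is {\rm obtuse on $O$} if there are $\sigma>0$ and a matrix $\B\in\R^{J\times(J-k)}$ with range $\ker H$ whose rows $b_j$ satisfy
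\begin{equation}\label{obtuse}
\cos\angle(\xi_j,\xi_l)+\la b_j,b_l\ra\le-\sigma
\end{equation}
for all $j\ne l$, $y\in O$, $\xi_j\in\ \Uparrow_y^{A_j}$ and $\xi_l\in\ \Uparrow_y^{A_l}$.
\end{definition}

\begin{example}
Let $J=2$, and suppose that $\cos\angle(\xi_1,\xi_2)\le-2s^2<0$ on $O$. Then $H=(1,-1)$ is obtuse, with $b_1=b_2=s$. The function $H\bd=d_1-d_2$ is in general not even semiconcave. Nevertheless, its level sets are homeomorphic to the fibers of the regular map $(y,t)\mapsto(d_1(y)+st,\,d_2(y)+st)$ on $O\times\R$.
\end{example}

The next lemma is our source of obtuse matrices. Some of the weights $\lambda_j$ may vanish, as they do in a partition of unity.

\begin{lemma}\label{dilation}
There is $\sigma=\sigma(k,J)>0$ with the following property. Let $v_1,\dots,v_J\in\R^k$ be unit vectors, and let $\lambda_j\ge0$ satisfy
\begin{equation}\label{frame}
\sum_j\lambda_jv_j=0,\qquad\sum_j\lambda_jv_jv_j^T=\mathrm{Id}.
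\end{equation}
Let $H_0$ be the matrix with columns $\lambda_jv_j$. Then every $H\in\R^{k\times J}$ with $|H-H_0|<\sigma$ has rank $k$, and there is $\B\in\R^{J\times(J-k)}$ with range $\ker H$ whose rows satisfy
$$\la v_j,v_l\ra+\la b_j,b_l\ra\le-2\sigma\qquad\text{for }j\ne l.$$
\end{lemma}

\begin{proof}
We first construct a symmetric positive semidefinite matrix $Q$ with range $\ker H_0$ such that
\begin{equation}\label{Q}
Q_{jl}<-\la v_j,v_l\ra\qquad\text{for }j\ne l.
\end{equation}

Suppose that all $\lambda_j$ are positive. Let $\Lambda:=\mathrm{diag}(\lambda_j)$, and let $\V$ be the matrix with rows $v_j^T$. Taking the trace in (\ref{frame}) gives $\sum_j\lambda_j=k$. By (\ref{frame}), the $k$ columns of $\Lambda^{1/2}\V$ and the vector $k^{-1/2}\Lambda^{1/2}\one$ are orthonormal. Let $P_\V$ and $P_\one$ be the orthogonal projections onto the span of these columns and onto the span of this vector. Put
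$$Q:=\Lambda^{-1}-\V\V^T-\tfrac1{2k}\one\one^T=\Lambda^{-1/2}\left(\mathrm{Id}-P_\V-\tfrac12P_\one\right)\Lambda^{-1/2}.$$
The first expression gives (\ref{Q}). The second shows that $Q$ is positive semidefinite and that its kernel is the range of $\Lambda\V=H_0^T$. Hence its range is $\ker H_0$.

In general, list the indices with $\lambda_j>0$ first, so that $H_0=(H_+,0)$. Let $Q_+$ be the matrix just constructed for these indices, and put
$$Q:=\begin{pmatrix}Q_+&-2\,\one\one^T\\-2\,\one\one^T&L\,\mathrm{Id}-2\,\one\one^T\end{pmatrix}.$$
Again (\ref{Q}) holds. Since $H_+\one=0$, we have $QH_0^T=0$. Since $Q_+$ is positive definite on $\ker H_+$, the matrix $Q$ is positive definite on $\ker H_0$ for large $L$. Thus $Q$ has the required properties.

Write $Q=\B_0\B_0^T$ with $\B_0\in\R^{J\times(J-k)}$. If $H$ is close to $H_0$, then it has rank $k$, and we obtain $\B$ by projecting the columns of $\B_0$ orthogonally onto $\ker H$. The inequalities (\ref{Q}) are strict. Hence one value of $\sigma$ works for all configurations in a neighborhood of the given configuration $(v_j,\lambda_j)$. The set of configurations satisfying (\ref{frame}) is compact, and the lemma follows.
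\end{proof}

\subsection{Families of Level Sets}

Obtuseness is all that is needed for the level sets of $H\bd$ to form a bundle, even when $H$ varies.

\begin{theorem}\label{levels}
Let $T$ be a topological space. Let $H:T\to\R^{k\times J}$ and $z:T\to\R^J$ be continuous, with $H(x)\one=0$ for all $x$. Put
$$E:=\{(y,x)\in O\times T:\ H(x)(\bd(y)-z(x))=0\}.$$
Let $x_*\in T$. Suppose that $H(x_*)$ is obtuse on $O$ and that $H(x_*)(\bd(y)-z(x_*))\ne0$ for all $y\in\overline O\setminus O$. Then the projection $E\to T$ is a trivial bundle over a neighborhood of $x_*$.
\end{theorem}

\begin{proof}
We realize $E$ as a pull-back of a regular map on a product space. Let $m:=J-k$ and $z_*:=z(x_*)$. Let $\B$ and $\sigma$ be as in (\ref{obtuse}) for $H(x_*)$. There is $t_*\in\R^m$ with $\B t_*=\one$. Consider the Euclidean space
$$\mathcal P:=\{p\in\R^{J\times m}:\ pt_*=0\},$$
and let $N$ be its dimension. Choose unit vectors $u,c_1,\dots,c_N\in\mathcal P$ which are the vertices of a regular simplex centered at $0$. Their mutual scalar products are negative, and $c_1,\dots,c_N$ form a basis. If $N=0$, put $u=0$ and omit the $c_i$ from what follows.

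Let $2\beta$ be the least singular value of $\B$, and fix $R$ with
\begin{equation}\label{R}
\beta(R-2)>1+\max_{\overline O}|\bd-z_*|.
\end{equation}
Let
$$\mathcal O:=O\times\{t\in\R^m:|t|<R\}\times\{p\in\mathcal P:|p|<1\}.$$
This is an open subset of the Alexandrov space $M\times\R^m\times\mathcal P$. For parameters $s,\tau>0$ we define on $\overline{\mathcal O}$
\begin{align*}
q(t,p)&:=s\la u,p\ra-\tau|t|^2-\tau|p|^2,\\
\Gamma(y,t,p)&:=\bd(y)+(\B+\tau p)\,t+q(t,p)\,\one,\\
g(y,t,p)&:=\big(\Gamma(y,t,p),\ \la c_1,p\ra,\dots,\la c_N,p\ra\big).
\end{align*}
We choose first $s$ small, and then $\tau$ small in terms of $s$. The remaining argument has two steps.

\begin{lemma}\label{isregular}
The map $g$ has admissible components and is regular at every point of $\mathcal O$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{isregular}]
On $\mathcal O$, the function $d_j(y)$ is the distance from the product of $A_j$ with a large closed ball. A nonzero linear function $\omega(t,p)$ is, up to an additive constant, a positive multiple of the distance from the product of $\overline O$ with a large compact piece of a distant hyperplane. For large $L$, the identity
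$$-\omega^2=(L\omega-\omega^2)+L(-\omega)$$
writes $-\omega^2$ as a sum of increasing concave functions of $\omega$ and of $-\omega$. Hence every concave quadratic polynomial in $(t,p)$ is admissible on $\mathcal O$. If $p_j$ denotes the $j$-th row of $p$, then
$$\Gamma_j=d_j(y)+\la b_j,t\ra+s\la u,p\ra+\tau\left(\la p_j,t\ra-|t|^2-|p|^2\right),$$
and the last term is concave. Thus all components of $g$ are admissible.

Directions tangent to $M$ are orthogonal to directions tangent to the Euclidean factor. On the polynomial parts, the product in Definition \ref{regular} is the Euclidean scalar product of the gradients. Therefore, uniformly on $\mathcal O$,
\begin{align*}
\la\Gamma_j,\Gamma_l\ra&\le-\sigma+s^2+O(\tau)<0&&\text{for }j\ne l,\\
\big\la\Gamma_j,\la c_i,\cdot\ra\big\ra&=s\la u,c_i\ra+O(\tau)<0,\\
\big\la\la c_i,\cdot\ra,\la c_{i'},\cdot\ra\big\ra&=\la c_i,c_{i'}\ra<0&&\text{for }i\ne i'.
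\end{align*}
Along the tangent vector $(0,t_*,-u)$, the derivative of $\Gamma_j$ is $1-s|u|^2+O(\tau)>0$, and that of $\la c_i,p\ra$ is $-\la c_i,u\ra>0$.
\end{proof}

From now on we identify $\R^N$ with $\mathcal P$ by means of the $c_i$, so that $g=(\Gamma,p)$.

\begin{lemma}\label{fibers}
Let $y\in\overline O$, $|p|\le1$ and $|z-z_*|<1$. The equation $\Gamma(y,t,p)=z$ has a solution with $|t|\le R$ if and only if $z-\bd(y)$ lies in the range of $\B+\tau p$. The solution is then unique, satisfies $|t|<R$, and depends continuously on $(y,p,z)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{fibers}]
Since $(\B+\tau p)t_*=\one$, we have
$$\Gamma(y,t,p)=\bd(y)+(\B+\tau p)\big(t+q(t,p)t_*\big).$$
This proves necessity. Conversely, suppose that $z-\bd(y)=(\B+\tau p)t'$. For small $\tau$ the least singular value of $\B+\tau p$ is at least $\beta$. Hence $t'$ is unique, depends continuously on the data, and satisfies $|t'|<R-2$ by (\ref{R}).

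For small $s$ and $\tau$, the map $t\mapsto q(t,p)t_*$ is $\frac12$-Lipschitz and bounded by $1$ on $\{|t|\le R\}$. The contraction principle applied to $t\mapsto t'-q(t,p)t_*$ proves the remaining assertions.
\end{proof}

By Lemma \ref{fibers} and the assumption on $\overline O\setminus O$, the point $(z_*,0)$ does not belong to the compact set $g(\overline{\mathcal O}\setminus\mathcal O)$. Let $\mathcal N$ be an open ball of radius less than $1$ around $(z_*,0)$ which misses this set. Then
\begin{equation}\label{bundle}
g:\mathcal O\cap g^{-1}(\mathcal N)\to\mathcal N
\end{equation}
is proper. By Lemmas \ref{isregular} and \ref{perelman}, it is a locally trivial fibration.

For $x$ near $x_*$, let $\B(x)$ be obtained by projecting the columns of $\B$ orthogonally onto $\ker H(x)$. Its range is $\ker H(x)$. Moreover $\B(x)t_*=\one$, because $\one\in\ker H(x)$. Hence
$$p(x):=\tau^{-1}(\B(x)-\B)$$
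is a continuous map into $\mathcal P$ with $p(x_*)=0$. By Lemma \ref{fibers}, over a neighborhood of $x_*$ the space $E$ is fiberwise homeomorphic to the pull-back of (\ref{bundle}) under $x\mapsto(z(x),p(x))$. This proves Theorem \ref{levels}.
\end{proof}

\section{Fibrations over Strained Spaces}

In Sections \ref{secstrainer} to \ref{secappl} we assume the hypotheses of Theorem \ref{main}. We multiply both metrics by $(\sqrt\delta\,\ell)^{-1}$. Then $M$ and $X$ have curvature $\ge-\delta$, and $h$ is a $\sqrt\delta$-submetry at scale $\delta^{-1/2}$. Applying (b) repeatedly along a shortest path shows that the image of $h$ is $\sqrt\delta$-dense in $X$.

\subsection{Strainers and Their Lifts}\label{secstrainer}

Let $\{x_\alpha\}$ be a maximal $1$-separated subset of $U$. At each $x_\alpha$ choose a $(k,\delta)$-strainer whose points have distance $\delta^{-1/4}$ from $x_\alpha$. We denote these points by $a_j$, where $j=(\alpha,i)$ and $i\in\{\pm1,\dots,\pm k\}$, and we write $-j:=(\alpha,-i)$. Let $A_j$ be the closure of $\{y\in M:\dd(h(y),a_j)\le\sqrt\delta\}$. This set is nonempty and compact. Put
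$$d^X_j:=\dd(a_j,\cdot),\qquad d^M_j:=\dd(A_j,\cdot).$$
Properties (a) and (b) give
\begin{equation}\label{lift}
d_j^M(y)=d_j^X(h(y))+\vk\quad\text{if }h(y)\in B_{100}(x_\alpha),\qquad \dd(A_j,A_{-j})\ge\dd(a_j,a_{-j})-\vk.
\end{equation}

All estimates will be made near one point $x_0$ of the net, which is arbitrary. Let $I$ be the set of indices $(\alpha,i)$ with $x_\alpha\in B_{10}(x_0)$. By Lemma \ref{chart}, its cardinality is bounded in terms of $k$. For $Y\in\{X,M\}$ put
$$\bd^Y:=(d^Y_j)_{j\in I},\qquad \varphi^Y:=\big(d^Y_{(0,1)},\dots,d^Y_{(0,k)}\big).$$
Thus $\varphi:=\varphi^X$ is the chart of Lemma \ref{chart} at $x_0$.

\begin{lemma}\label{linear}
There are unit vectors $v_j\in\R^k$, $j\in I$, such that $v_{-j}=-v_j$ and $v_{(\alpha,1)},\dots,v_{(\alpha,k)}$ are orthonormal for each $\alpha$, with the following properties. Here $\V$ denotes the matrix with rows $v_j^T$.
\begin{itemize}
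\item[(i)] If $h(y),x\in B_{20}(x_0)$, then $\bd^M(y)-\bd^X(x)=\V\big(\varphi(h(y))-\varphi(x)\big)+\vk$.
\item[(ii)] If $h(y)\in B_{10}(x_0)$, $\xi_j\in\ \Uparrow_y^{A_j}$ and $\xi_l\in\ \Uparrow_y^{A_l}$, then $\cos\angle(\xi_j,\xi_l)=\la v_j,v_l\ra+\vk$.
\item[(iii)] If $h(y)\in B_{10}(x_0)$ and $r:=\dd(y,y')\le2$, then $w:=\varphi^M(y')-\varphi^M(y)$ satisfies
$$|w|\le(1+\vk)r,\qquad\bd^M(y')-\bd^M(y)=\V w+\vk r.$$
\item[(iv)] If $h(y)\in B_{10}(x_0)$ and $e\in\R^k$ is a unit vector, then there is a nontrivial unit speed shortest path $c$ starting at $y$ with $\varphi^M(c(t))-\varphi^M(y)=(e+\vk)t$.
\end{itemize}
Statements (ii) and (iii) also hold with $X$, $\mathrm{id}$, $\{a_j\}$ in place of $M$, $h$, $A_j$.
\end{lemma}

\begin{proof}
We argue for $M$; the same arguments apply to $X$. Let $h(y)\in B_{20}(x_0)$ and $0<r=\dd(y,y')\le20$. Let $\eta$ be the direction of a shortest path from $y$ to $y'$, and let $\xi_j\in\ \Uparrow_y^{A_j}$ be arbitrary. By (\ref{lift}) and angle comparison, $\angle(\xi_j,\xi_{-j})\ge\pi-\vk$. Triangles in $\Sigma_y$ have perimeter at most $2\pi$. Together with the triangle inequality, this gives
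\begin{equation}\label{antipodal}
\cos\angle(\xi_j,\eta)+\cos\angle(\xi_{-j},\eta)=\vk.
\end{equation}
Write $\Delta_j:=d^M_j(y')-d^M_j(y)$. Hinge comparison yields $\Delta_j\le(-\cos\angle(\xi_j,\eta)+\vk)r$, and hence $\Delta_j+\Delta_{-j}\le\vk r$. The same argument at $y'$ yields $\Delta_j+\Delta_{-j}\ge-\vk r$. Consequently
\begin{equation}\label{firstvar}
\Delta_j=\big(-\cos\angle(\xi_j,\eta)+\vk\big)\,r,\qquad\Delta_j+\Delta_{-j}=\vk r.
\end{equation}

(i) By Lemma \ref{chart}, the transition map from $\varphi$ to the chart at $x_\alpha$ is $(1+\vk)$-bi-Lipschitz on the Euclidean ball $B_{30}(\varphi(x_0))$. By the Arzel\`a-Ascoli theorem it is $\vk$-close to an isometry. Hence there are orthonormal vectors $v_{(\alpha,1)},\dots,v_{(\alpha,k)}$ such that
$$d^X_j(x)=d^X_j(x_0)+\la v_j,\varphi(x)-\varphi(x_0)\ra+\vk\qquad\text{on }B_{20}(x_0).$$
For $\alpha=0$ we take the standard basis. By (\ref{firstvar}) in $X$, the same formula holds for $-j$ with $v_{-j}:=-v_j$. Now (i) follows from (\ref{lift}).

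(ii) Let $y'$ be the point at distance $1$ from $y$ on the shortest path to $A_l$ with direction $\xi_l$. Put $w':=\varphi(h(y'))-\varphi(h(y))$. Then $|w'|\le1+\vk$ by (a), and $\la v_l,w'\ra=-1+\vk$ by (i). Thus $w'=-v_l+\vk$. By (\ref{firstvar}) and (i),
$$\cos\angle(\xi_j,\xi_l)=-\Delta_j+\vk=-\la v_j,w'\ra+\vk=\la v_j,v_l\ra+\vk.$$

(iii) We claim that for all $c\in\R^I$ with $|c|\le2$,
\begin{equation}\label{bessel}
\Big|\sum_jc_j\cos\angle(\xi_j,\eta)\Big|\le\Big|\sum_jc_jv_j\Big|+\vk.
\end{equation}
Put $\rho:=|\sum_jc_jv_j|$. Apply Lemma \ref{langschroeder} to $\eta$ with weight $t>0$ and, for each $j$, to the direction $\xi_j$ or $\xi_{-j}$ with weight $|c_j|$, according to the sign of $c_j$. By (ii) and (\ref{antipodal}),
$$\rho^2+2t\sum_jc_j\cos\angle(\xi_j,\eta)+t^2\ge-\vk_0(1+t)$$
for a positive number $\vk_0$ of type $\vk$. The choice $t=\rho+\sqrt{\vk_0}$ bounds the sum from below by $-\rho-\vk$. Replacing $c$ by $-c$ proves (\ref{bessel}).

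By (\ref{firstvar}), it follows that $|\sum_jc_j\Delta_j|\le(\rho+\vk)r$. Unit vectors $c$ supported on the indices $(0,1),\dots,(0,k)$ give the first assertion of (iii). The linear relations $v_j-\sum_{i=1}^k\la v_j,v_{(0,i)}\ra v_{(0,i)}=0$ give the second.

(iv) By Lemma \ref{chart}, (a) and (b), there is $y''$ with
$$\varphi(h(y''))=\varphi(h(y))+e+\vk,\qquad\dd(y,y'')=1+\vk.$$
Let $c$ be a shortest path from $y$ to $y''$. By (i), the assertion holds at its endpoint. By (\ref{firstvar}), the quotient $(\varphi^M(c(t))-\varphi^M(y))/t$ is independent of $t$ up to $\vk$.
\end{proof}

\subsection{A Matching between the Two Spaces}

We now write down a system of equations which does not refer to any chart. On $X':=\bigcup_\alpha B_2(x_\alpha)$ put
$$\psi_\alpha:=\max\{3-\dd(x_\alpha,\cdot),0\},\qquad\theta_{(\alpha,i)}:=\psi_\alpha\Big/\Big(2\sum_\beta\psi_\beta^2\Big)^{1/2}.$$
The local Lipschitz constants of these functions, and the number of them which are nonzero at a point, are bounded in terms of $k$.

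Let $j=(\alpha,i)$ and $l=(\beta,i')$ with $i,i'>0$. If $\dd(x_\alpha,x_\beta)<6$, choose one of the points $x_\alpha,x_\beta$ and directions from it to $a_j$ and $a_l$. Let $\gamma_{jl}=\gamma_{lj}$ be the cosine of the angle between these directions. Otherwise put $\gamma_{jl}:=0$. Extend this to all indices by $\gamma_{-j,l}=\gamma_{j,-l}=-\gamma_{jl}$. For $x\in X'$ define the symmetric matrices
$$\Theta(x):=\mathrm{diag}(\theta_j(x)),\qquad P(x):=\big(\theta_j(x)\gamma_{jl}\theta_l(x)\big)_{j,l}.$$
They have only finitely many nonzero entries. Let $\Pi(x)$ be the orthogonal projection onto the sum of the eigenspaces of $P(x)$ with eigenvalues larger than $\frac12$.

\begin{definition}[Matched pair]
A pair $(y,x)\in M\times X'$ is {\rm matched} if $\dd(h(y),x)\le1$ and
\begin{equation}\label{match}
\Pi(x)\,\Theta(x)\,\big(d^M_j(y)-d^X_j(x)\big)_j=0.
\end{equation}
\end{definition}

The coefficients in (\ref{match}) depend on $x$ but not on $y$. This is what will allow us to apply Theorem \ref{levels}.

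\begin{lemma}\label{localform}
On $X'\cap B_7(x_0)$, equation (\ref{match}) is equivalent to
$$H(x)\big(\bd^M(y)-\bd^X(x)\big)=0,$$
where $H(x)\in\R^{k\times I}$ is Lipschitz in $x$ with a constant depending only on $k$, and
$$H(x)\one=0,\qquad H(x)=\V^T\Theta(x)^2+\vk,\qquad H(x)\V=\mathrm{Id}+\vk.$$
Moreover, the vectors $v_j$ and the weights $\lambda_j:=\theta_j(x)^2$ satisfy (\ref{frame}).
\end{lemma}

\begin{proof}
For these $x$, all indices with $\theta_j(x)\ne0$ belong to $I$. The identities (\ref{frame}) follow from $v_{-j}=-v_j$, the orthonormality in Lemma \ref{linear} and the normalization of the $\theta_j$. Thus $W:=\Theta(x)\V$ satisfies $W^TW=\mathrm{Id}$, and $WW^T$ is an orthogonal projection of rank $k$.

By Lemma \ref{linear}(ii) for $X$, we have $P(x)=WW^T+\vk$. Hence the eigenvalues of $P(x)$ are $\vk$-close to $0$ or $1$. It follows that $\Pi(x)=WW^T+\vk$ has rank $k$ and depends on $P(x)$ in a uniformly Lipschitz way. In particular, $W^T$ is injective on the range of $\Pi(x)$.

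We put $H(x):=W^T\Pi(x)\Theta(x)$. The equivalence of the two equations, the Lipschitz bound and the two estimates follow. Finally, $\gamma_{j,-l}=-\gamma_{jl}$ implies $P(x)\Theta(x)\one=0$, and therefore $H(x)\one=0$.
\end{proof}

\begin{lemma}\label{exist}
If $\dd(h(y),x_0)<\frac32$, then $y$ belongs to a matched pair. Every matched pair $(y,x)$ with $x\in B_2(x_0)$ satisfies $\dd(h(y),x)\le\vk$ and $\bd^M(y)-\bd^X(x)=\vk$.
\end{lemma}

\begin{proof}
By Lemmas \ref{linear}(i) and \ref{localform}, for $x\in B_2(x_0)$ and $h(y)\in B_{20}(x_0)$ we have
$$F(y,x):=H(x)\big(\bd^M(y)-\bd^X(x)\big)=\varphi(h(y))-\varphi(x)+\vk.$$
This proves the second assertion. If $\dd(h(y),x_0)<\frac32$, it also shows that the continuous map $w\mapsto w+F(y,\varphi^{-1}(w))$ sends the closed ball of radius $\frac14$ around $\varphi(h(y))$ into itself. Brouwer's fixed point theorem gives a matched pair.
\end{proof}

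\begin{lemma}[Comparison of two pairs]\label{twopairs}
Let $(y,x)$ and $(y',x')$ be matched, with $x\in B_2(x_0)$ and $r:=\dd(y,y')\le2$. Then
$$\dd(x,x')\le(1+\vk)r,\qquad\varphi(x')-\varphi(x)=\varphi^M(y')-\varphi^M(y)+\vk r.$$
In particular, $y=y'$ implies $x=x'$.
\end{lemma}

\begin{proof}
By (a) and Lemma \ref{exist}, we have $r':=\dd(x,x')\le r+\vk$. Subtracting the two equations gives
\begin{align*}
0={}&H(x')\Big(\big(\bd^M(y')-\bd^M(y)\big)-\big(\bd^X(x')-\bd^X(x)\big)\Big)\\
&+\big(H(x')-H(x)\big)\big(\bd^M(y)-\bd^X(x)\big).
\end{align*}
The second line equals $\vk r'$ by Lemmas \ref{localform} and \ref{exist}. In the first line we apply Lemma \ref{linear}(iii) in $M$, and in $X$ to the two halves of a shortest path from $x$ to $x'$. Using $H(x')\V=\mathrm{Id}+\vk$, we obtain
$$\varphi(x')-\varphi(x)=\varphi^M(y')-\varphi^M(y)+\vk(r+r').$$
Thus $(1-\vk)r'\le(1+\vk)r$, and both assertions follow.
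\end{proof}

\subsection{Application to Collapsing Spaces. I}\label{secappl}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M'$ be the set of points of $M$ which belong to a matched pair. By Lemmas \ref{exist} and \ref{twopairs}, the matched pairs form the graph of a map $f:M'\to X'$. This map satisfies $\dd(f,h)\le\vk$, and it is $(1+\vk)$-Lipschitz on pairs of points at distance at most $2$. We need one further property.

\begin{lemma}\label{open}
Let $y\in M'$ with $\dd(f(y),U)\le\frac1{10}$. Then $M'$ contains the closed ball $\overline B_{1/4}(y)$. For every $x'$ with $\dd(f(y),x')\le\frac1{10}$ there is $y'$ in this ball with
$$f(y')=x',\qquad\dd(y,y')\le(1+\vk)\,\dd(f(y),x').$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{open}]
Choose the net point $x_0$ with $\dd(f(y),x_0)\le\frac{11}{10}$. Then $h$ maps $\overline B_{1/4}(y)$ into $B_{3/2}(x_0)$, and the first assertion follows from Lemma \ref{exist}.

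By Lemmas \ref{linear}(iv) and \ref{twopairs}, there is a positive number $\vk_1$ of type $\vk$ with the following property. For each point of $B_{1/4}(y)$ and each unit vector $e$, there is a unit speed shortest path $c$ starting at that point such that, for small $t$,
\begin{equation}\label{move}
|\varphi(f(c(t)))-\varphi(f(c(0)))-te|\le\vk_1t.
\end{equation}
Let $y'$ minimize the function
$$|\varphi(f(\cdot))-\varphi(x')|+(1-2\vk_1)\,\dd(y,\cdot)$$
on $\overline B_{1/4}(y)$. Comparison with the value at $y$ gives $\dd(y,y')\le(1+\vk)\dd(f(y),x')<\frac18$. Suppose that $f(y')\ne x'$, and apply (\ref{move}) at $y'$ with $e$ pointing from $\varphi(f(y'))$ to $\varphi(x')$. For small $t$, the function decreases by at least $\vk_1t$. This contradicts minimality.
\end{proof}

Put $\hat U:=f^{-1}(U)$. This set is open by Lemma \ref{open}. Given $x'\in U$, there is $y$ with $\dd(h(y),x')\le\sqrt\delta$. Then $y\in M'$ and $\dd(f(y),x')\le\vk$, so that Lemma \ref{open} gives a preimage of $x'$. Hence $f:\hat U\to U$ is surjective. For small $\delta$, assertion (i) follows from Lemma \ref{exist} after undoing the rescaling, and (ii) follows from Lemmas \ref{twopairs} and \ref{open}.

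It remains to prove local triviality. Fix $x_*\in U$ and a net point $x_0$ with $\dd(x_*,x_0)\le1$. Let $O$ be the open $\frac14$-neighborhood of the bounded set $f^{-1}(x_*)$, and put $T:=U\cap B_{1/10}(x_*)$. Then $\dd(h(y),x)\le1$ on $\overline O\times T$. On this set, a pair is therefore matched if and only if
$$H(x)\big(\bd^M(y)-\bd^X(x)\big)=0.$$
In particular, the solutions in $\overline O$ for $x=x_*$ are exactly the points of $f^{-1}(x_*)$. Thus this fiber is compact, and there are no solutions in $\overline O\setminus O$. Moreover, $f^{-1}(T)\subset O$ by Lemma \ref{open}. Hence the set $E$ of Theorem \ref{levels}, formed with $\bd=\bd^M$ and $z=\bd^X$, is the graph of $f$ over $f^{-1}(T)$.

By Lemma \ref{localform}, the matrix $H(x_*)$ is $\vk$-close to a matrix $H_0$ as in Lemma \ref{dilation}. Since the cardinality of $I$ is bounded in terms of $k$, the number $\sigma$ in that lemma has a positive lower bound depending only on $k$. For small $\delta$, Lemmas \ref{dilation} and \ref{linear}(ii) give
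$$\cos\angle(\xi_j,\xi_l)+\la b_j,b_l\ra\le-2\sigma+\vk\le-\sigma\qquad\text{on }O,\quad j\ne l.$$
Thus $H(x_*)$ is obtuse on $O$. By Theorem \ref{levels}, the map $f$ is a trivial bundle over a neighborhood of $x_*$.
\end{proof}

\subsection{Application to Collapsing Spaces. II}

As in the Riemannian case \cite{y91}, we pass to the maximal free abelian cover. We use equivariant Gromov-Hausdorff convergence \cite{fy92}, and the theorem of Fukaya and Yamaguchi \cite{fy94} that the isometry group of an Alexandrov space is a Lie group.

\begin{proof}[Proof of Theorem \ref{torus}]
Suppose that $M_i$ is a sequence of counterexamples of dimension $n$ with $D_i:=\mathsf{diam}(M_i)\to0$. By Gromov's short basis argument, which uses only Toponogov's theorem, the number of generators of $\pi_1(M_i)$ is bounded in terms of $n$. We may therefore assume that $b:=b_1(M_i)\ge1$ does not depend on $i$.

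Let $\tilde M_i$ be the cover of $M_i$ with deck group $G_i:=H_1(M_i;\Z)/\mathrm{torsion}\cong\Z^b$. Fix $o_i\in\tilde M_i$, and put $\|g\|:=\dd(o_i,go_i)$ for $g\in G_i$. The finite symmetric set $\{g:\|g\|\le1\}$ generates $G_i$. Let $K_i$ be its convex hull in $G_i\otimes\R$. By John's theorem we may identify $G_i\otimes\R$ with $\R^b$ in such a way that
$$\overline B_1(0)\subset K_i\subset\overline B_{\sqrt b}(0).$$
Choose a $G_i$-equivariant map $h_i:\tilde M_i\to G_i\subset\R^b$ with $h_i(o_i)=0$ and $\dd(y,h_i(y)o_i)\le D_i$.

If $N$ is a positive integer and $\|g\|\le1/N$, then $Ng\in K_i$, so that $|g|\le\sqrt b/N$. Suppose that $D_i\le1/(4N)$. Subdividing a shortest path into pieces of length at most $1/(2N)$, we obtain
$$|h_i(y)-h_i(y')|\le\sqrt b\,\big(2\,\dd(y,y')+1/N\big).$$
Along a subsequence, $(\tilde M_i,o_i,G_i)$ converges equivariantly to a triple $(Y,o,G)$. By the last estimate we may also assume that $h_i$ converges, uniformly on bounded sets, to a Lipschitz map $L:Y\to\R^b$. It satisfies $L(gy)=L(go)+L(y)$ for $g\in G$.

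The group $G$ is an abelian Lie group. It acts transitively because $D_i\to0$, and hence simply transitively. Thus $Y$ is a connected abelian Lie group with an invariant length metric. Such a metric comes from a norm on the Lie algebra, and this norm is Euclidean because $Y$ has a lower curvature bound.

The map $L$ is a homomorphism, so its image is a linear subspace. By the choice of $K_i$, the convex hull of $L(\overline B_1(o))$ contains the unit ball. Hence $L$ is surjective. We replace the norm of $\R^b$ by the Euclidean quotient norm for which $L$ is a Riemannian submersion, and thus a submetry.

By convergence, there are $\mu_i\to0$ such that $h_i$ satisfies (a) and (b) with $\mu=\mu_i$ and $\ell=1$ for all $y\in B_1(o_i)$. By equivariance, this holds for all $y\in\tilde M_i$. Choose positive integers $N_i$ such that the lattice $N_iG_i\subset\R^b$ has no nonzero vector of length less than $10$. Then $h_i$ descends to a $\mu_i$-submetry at scale $1$,
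$$\tilde M_i/N_iG_i\to\R^b/N_iG_i.$$
The domain is a finite cover of $M_i$. The target is a flat torus, each point of which has a $(b,\delta)$-strainer of length $1$ for every $\delta>0$. For large $i$, Theorem \ref{main} provides a locally trivial fibration between these spaces. This contradicts the choice of $M_i$.
\end{proof}

\end{document}
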